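\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\title{Finite cyclicity of almost every Gevrey family\\ of circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{mytheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newenvironment{theorem-proof}[1]
{\medskip\noindent\underline{Proof of Theorem~\ref{#1}} \newline}
{\hfill $\Box$\medskip}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Gev}{\mathcal G}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Tc}{\mathcal T}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cyc}{\mathrm{Cyc}}
\newcommand{\eps}{\epsilon}

\begin{document}

\maketitle

\begin{abstract}
We prove that in almost every finite-parameter family of circle
diffeomorphisms of Gevrey class $s>2$ the number of periodic trajectories
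is bounded uniformly in the parameter, and that the same holds for
differential equations on the torus. ``Almost every'' refers to Haar
prevalence. The maps need not be close to rotations, and nothing is assumed
about their rotation numbers. For $C^\infty$ families of circle
diffeomorphisms the statement is false.
\end{abstract}

\section{Introduction}

In its usual form the Hilbert--Arnold problem concerns the sphere: is there
a common bound on the number of limit cycles of all vector fields in a
typical finite-parameter family? (See \cite{Il}.) Ilyashenko and Yakovenko
\cite{IY} solved it for families with elementary singular points, and a
recent preprint of Gulkanov \cite{Gu} derives the general case from the
manuscript \cite{OA}. We use none of these results.

For differential equations on the torus, and for circle diffeomorphisms,
the answer is negative if typical means Baire generic. Kozlovski \cite{Ko}
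pointed out that this follows from Herman's theorem, and a proof can be
found in the paper of Shilin \cite{Sh}. What remains is the measure
theoretic question: is there a bound in \emph{almost every} family?

Kozlovski studied an infinitesimal version of this question. In the family
$x\mapsto x+r+af(x)$ he fixed a rotation number, counted the attractors in
the limit $a\to0$, and only then varied the rotation number. He showed that
this count is unbounded for Haar prevalent $f$ of finite smoothness, and
bounded for Haar prevalent analytic $f$. Because of the order of the
limits, this gives no bound on any open set of parameters. A bound for a
whole family is known when $f$ is a trigonometric polynomial
(Yakobson \cite{Ya}).

In this paper we count all periodic trajectories at all parameter values of
an arbitrary family. We show that the answer is positive in every Gevrey
class of order $s>2$, for maps and for flows, and that smoothness alone is
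not enough.

The proof starts from the observation that a map with many periodic
trajectories has a return map exponentially close to the identity on some
interval. For a single parameter value this is very improbable, and one
would like to finish by discretising the parameter and applying the
Borel--Cantelli lemma, in the spirit of Kaloshin and Hunt \cite{KH}. The
obstacle is the saddle-node bifurcation. Close to it trajectories spend an
arbitrarily long time in a bottleneck, so the return map depends on the
parameter arbitrarily fast. It is classical that such a passage is described
by one extra parameter, a phase (see \cite{NPT}). But the return map can in
turn be close to a saddle-node, and there is no bound on the number of
phases.

We deal with this by a surgery. Changing one coefficient of the random
perturbation, we open a bottleneck and change the passage through it only by
an exponentially small amount. The new value of the coefficient is one more
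unknown. Its old value, which is random, satisfies one more equation, since
the bottleneck was almost closed. So the excess of equations over unknowns
does not depend on the number of bottlenecks, and all the equations involve
only comparatively short trajectories.

\section{Statements of results}

Let $\T=\R/\Z$. We identify orientation preserving circle diffeomorphisms
with their lifts. The rotation number of $f$ is $\rho(f)$, and
$N(f)\le\infty$ is the number of all its periodic trajectories.

A function $\phi$ on $[0,1]^k\times\T$ defines the family
$f_t(x)=x+\phi(t,x)$. In order to work in a linear space we do not require
all $f_t$ to be diffeomorphisms. For $a>0$ put
$$
\cyc_a(\phi)=\sup\{N(f_t):\ t\in[0,1]^k,\ \min Df_t\ge a\}.
$$
The condition $\cyc_a(\phi)\ge N$ defines an $F_\sigma$ set.

\begin{definition}
The family has \emph{finite cyclicity} if $\cyc_a(\phi)<\infty$ for all
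$a>0$.
\end{definition}

For a family of diffeomorphisms this just says that $\sup_tN(f_t)<\infty$.

\begin{definition}[\cite{Ch}, \cite{HSY}]
A Borel subset of a complete metric linear space is \emph{Haar null} if
some compactly supported probability measure vanishes on all its
translates. Its complement is then \emph{Haar prevalent}.
\end{definition}

\subsection{Gevrey families}

Let $\Gev^s_h$ be the Banach space of functions with finite norm
$$
\|\phi\|_{s,h}=\sup_\alpha
\frac{\|\partial^\alpha\phi\|_{C^0}}{h^{|\alpha|}\,|\alpha|!^{\,s}},
$$
and let $\Gev^s=\bigcup_{h>0}\Gev^s_h$. For $s>1$ this class contains all
analytic functions, as well as bump functions.

\begin{mytheorem}\label{thr:main}
For all $s>2$, $h>0$ and $k\ge1$, finite cyclicity is Haar prevalent in
$\Gev^s_h([0,1]^k\times\T)$.

More precisely, let $0<\theta<1/s$. There is a probability measure $\mu$,
supported on an arbitrarily small compact subset of $\Gev^s_h(\T)$, such
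that for every $k$, every $\phi\in\Gev^s([0,1]^k\times\T)$ and every $a>0$
there is $C$ with
$$
\mu\{\omega:\ \cyc_a(\phi+\omega)\ge N\}\le C\exp(-N^\theta)
\quad\mbox{for all }N.
$$
\end{mytheorem}

Notice that the perturbation $\omega$ does not depend on the parameter, and
that one measure serves all families with any number of parameters.

\subsection{Smooth families}

Some control of the growth of the derivatives is necessary.

\begin{mytheorem}\label{thr:smooth}
For every $k\ge1$ the families of diffeomorphisms with infinite cyclicity
form a subset of $C^\infty([0,1]^k\times\T)$ which is not Haar null.
\end{mytheorem}

\subsection{Summary}

The table shows when finite cyclicity is typical.

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Space & Notion of typicality & Answer\\
\hline
$C^r$, $C^\infty$ & Baire & no \cite{Ko}, \cite{Sh}\\
$C^\infty$ & Haar & no (Theorem~\ref{thr:smooth})\\
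$\Gev^s_h$, $s>2$ & Haar & yes (Theorem~\ref{thr:main})\\
\hline
\end{tabular}
\end{center}

Our method does not give prevalence inside the classes $1\le s\le2$.
Theorem~\ref{thr:main} applies to analytic families, but the perturbation
is then not analytic.

\subsection{Torus vector fields}

\begin{mytheorem}\label{thr:torus}
Let $s>2$, $h>0$ and $0<\theta<1/s$. There is a probability measure $\mu$,
supported on an arbitrarily small compact subset of $\Gev^s_h(\T^2)$, with
the following property. Let $V_t=(v_1,v_2)$, $t\in[0,1]^k$, be any family of
vector fields on $\T^2$ with $v_1,v_2\in\Gev^s([0,1]^k\times\T^2)$ and
$v_2>0$. Then there is $C$ such that, for all $N$, the $\mu$-probability that
some field of the family $V_t+(\omega,0)$ has at least $N$ closed
trajectories is at most $C\exp(-N^\theta)$.
\end{mytheorem}

Thus the Hilbert--Arnold problem for differential equations on the torus has
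a positive answer for Haar prevalent families of these classes.

\section{The random perturbation}
\label{sec:random}

Fix $\eps\in(0,1/4)$ so small that $(1-\eps)/s>\theta$ and
\begin{equation}\label{eq:eps}
\frac{s/2+3\eps}{s-1-\eps}<1-2\eps .
\end{equation}
This is possible because $s>2$. To a large integer $n$ we attach four scales:
$$
\gamma=n^{-s-3\eps},\qquad \tau=Wn^{-s},\qquad \sigma=n^{-s/2-3\eps},\qquad
\lambda=\exp(-n^{1-\eps}).
$$
Here $W$ is a large constant depending on $s$ and $h$.

Below, $C$ and $c$ are positive constants which may depend on the fixed data
($s,h,\eps,k,a$ and the family), but not on $n$, the parameter or the
perturbation. We write $A\asymp B$ if $cB\le A\le CB$, and $A\ll B$ if
$A/B\to0$ as $n\to\infty$. For example, $n\gamma\ll\sigma$ and
$\tau\ll\sigma$. The endpoints of an interval may be written in either
order.

Let $\chi\ge0$ be a function of Gevrey class $1+\eps$ supported in $[-1,1]$,
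with $\chi(0)>0$ and $\int\chi=1$. Let $\kappa(x)=(\sin x/x)^4$; by
Bernstein's inequality $|D^j\kappa|\le4^j$. Put
$$
\chi_\sigma(x)=\sigma^{-1}\chi(x/\sigma),\qquad
\kappa_n(x)=\kappa(x/\tau)\chi(x/\sigma).
$$
There are two kinds of functions of \emph{generation} $n$ on the circle:
\begin{itemize}
\item \emph{plateaus} $\lambda\,\mathbf 1_A*\chi_\sigma$, where $A$ is the
whole circle or an arc with endpoints in $\sigma\Z\cap[0,1)$;
\item \emph{peaks} $e^{-n/2}\kappa_n(x-x')$, where $x'\in\tau\Z\cap[0,1)$.
\end{itemize}
Their number is at most $n^C$. Since $B^j/j!^u\le\exp(uB^{1/u})$,
inequality (\ref{eq:eps}) shows that for large $n$ a plateau has
$\Gev^s_h$-norm at most $\lambda\exp(n^{1-2\eps})$. In the same way a peak
has norm at most $e^{-n/3}$ if $W$ is large. So the sum of the norms of all
functions $\psi$ of generations $n\ge n_0$ is finite and tends to zero as
$n_0\to\infty$. We let $\mu$ be the distribution of
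$$
\omega_\xi=\sum_\psi\xi_\psi\psi,
$$
where the $\xi_\psi$ are independent and uniformly distributed in $[0,1]$.

Put $f=f_{t,\xi}=f_t+\omega_\xi$. For a peak of generation $n$ we will also
use the variable $z_\psi=e^{-n/2}\xi_\psi$. The following properties are
evident. They hold for large $n$, uniformly in $t$ and in the larger range
$\xi_\psi\in[-1,2]$.
\begin{itemize}
\item[(P1)] $|D^jf|\le C^jj!^s$ for $j\ge1$.
\item[(P2)] Regard $f$ as a function of $x$, $t$, the variables $\xi_\psi$
of the plateaus of generation $n$ and the variables $z_\psi$ of the peaks of
generation $n$. Its partial derivatives of order $1\le j\le n$ are bounded
by $n^{Cj}$.
\item[(P3)] For every arc $A$ there is a plateau $\psi$ of generation $n$
such that, for all $t,\xi$, we have
$0\le\partial f/\partial\xi_\psi\le C\lambda$, this derivative is at least
$c\lambda$ on $A$, and it vanishes outside the $C\sigma$-neighbourhood of
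$A$.
\item[(P4)] For all $t,\xi,x_0$ there is a peak $\psi$ of generation $n$ such
that, at these $t,\xi$,
$$
\frac{\partial f}{\partial z_\psi}(x_0)\ge c,\qquad
0\le\frac{\partial f}{\partial z_\psi}(x)\le
C\Big(1+\frac{|x-x_0|}\tau\Big)^{-2}.
$$
Outside the $C\sigma$-neighbourhood of $x_0$ this derivative vanishes for all
values of $t,\xi$.
\end{itemize}

Nothing else about the dependence on $\xi$, apart from continuity, will be
used. Theorem~\ref{thr:main} follows from the next statement, whose proof
occupies Sections~\ref{sec:geometry}--\ref{sec:count}.

\begin{proposition}\label{pr:main}
Assume (P1)--(P4), and let $N$ be large. The probability that there is $t$
with $\min Df_{t,\xi}\ge a$ and $N(f_{t,\xi})\ge N$ is at most
$\exp(-cN^{(1-\eps)/s})$.
\end{proposition}

\section{Maps with rational rotation number}
\label{sec:geometry}

Let $f$ satisfy (P1), $Df\ge a$ and $\rho(f)=p/q$ in lowest terms. Let
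$p_\nu/q_\nu$, $0\le\nu\le M$, be the convergents of $p/q$ given by Euclid's
algorithm, and let $p_{-1}=1$, $q_{-1}=0$. Put $G_\nu=f^{q_\nu}-p_\nu$ and
$\beta_\nu=|\rho(G_\nu)|$, so that
$$
1=\beta_{-1}>\dots>\beta_{M-1}=1/q>\beta_M=0 .
$$
For $-1\le\nu<M$ define
$$
m_\nu=|G_\nu-\id|>0,\qquad \ell_\nu=\max m_\nu=m_\nu(x_\nu),\qquad
U_\nu(x)=[G_\nu^{-3}x,G_\nu^3x],
$$
where $x_\nu$ is a point of maximum. We write $\ell=\ell_{M-1}$.

We use two elementary facts. First, the maps $f^i-j$ form a commutative
group, and if $\rho(g)<\rho(g')$ in this group, then $g<g'$ everywhere. In
particular $\ell_\nu$ decreases with $\nu$. Second, consecutive numbers of the
form $ip/q-j$ with $0\le i<q_{\nu+1}$ differ by at least $\beta_\nu$ and by
less than $2\beta_\nu$.

The next lemma adapts estimates of Yoccoz \cite{Yo}. We include the proof
because we need rational rotation numbers and the dependence on the order of
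the derivative.

\begin{lemma}\label{lm:yoccoz}
Let $-1\le\nu\le\nu'<M$.
\begin{itemize}
\item[(a)] $\sum_{0\le i<q_{\nu+1}}m_\nu(f^ix)\le C$. For all $x,y$ there are
$y'\in[x,G_\nu x]$ and $|i|\le2q_{\nu+1}$ with $y=f^i(y')$ modulo $1$.
\item[(b)] $Df^i(x)\asymp m_{\nu'}(f^ix)/m_{\nu'}(x)$ for $|i|\le4q_{\nu+1}$.
\item[(c)] $|\log DG_\nu|\le C\ell_\nu^{1/2}$. Moreover,
$m_\nu\asymp m_\nu(x)$ on $U_\nu(x)$, $m_{\nu'}\le Cm_\nu$,
$DG_{\nu+1}\asymp1$ and $\ell_\nu\le Ce^{-c\nu}$.
\item[(d)] For all $r\ge2$,
$$
|D^rG_{\nu+1}|\le r!\,
\bigg(C\,\frac{\ell_\nu^{1/2}+\ell_\nu r^{s-1}}{m_\nu}\bigg)^{r-1}.
$$
\end{itemize}
\end{lemma}

\begin{proof}
If two maps of the group send $y$ into $U_\nu(x)$, their rotation numbers
differ by at most $6\beta_\nu$. Hence $q_{\nu+1}$ consecutive images of
$U_\nu(x)$ cover the circle with multiplicity at most $7$. This gives the sum
in (a), and bounded distortion of $f^i$ on $U_\nu(x)$ for
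$|i|\le4q_{\nu+1}$. Since $f^i$ commutes with $G_{\nu'}$, (b) follows.
Arrange the maps $f^{-i}+j$, $0\le i<q_{\nu+1}$, by rotation number.
Consecutive ones differ in rotation number by less than $2\beta_\nu$, so one
of them sends $y$ into $[x,G_\nu^2x]$. Applying $G_\nu^{-1}$ if necessary, we
get the rest of (a).

We have $DG_\nu(x_\nu)=1$. Write $y=f^i(y')$ as in (a), with
$y'\in[x_\nu,G_\nu x_\nu]$. Then
\begin{equation}\label{eq:denjoy}
DG_\nu(y)=\frac{Df^i(G_\nu y')}{Df^i(y')}\cdot
\frac{Df^{q_\nu}(y')}{Df^{q_\nu}(x_\nu)} .
\end{equation}
So $DG_\nu\asymp1$ and $m_\nu\asymp m_\nu(x)$ on $U_\nu(x)$. This implies
$m_{\nu'}\le Cm_\nu$ and, by (b), $DG_{\nu+1}\asymp1$. If $\nu+2<M$, then
$\beta_\nu>2\beta_{\nu+2}$ gives
$m_\nu\ge m_{\nu+2}+m_{\nu+2}\circ G_{\nu+2}\ge(1+c)m_{\nu+2}$. Thus
$\ell_\nu\le Ce^{-c\nu}$.

Let $S$ denote the Schwarzian derivative. By (a) and (b), for
$|i|\le4q_{\nu+1}$,
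\begin{equation}\label{eq:schw}
|Sf^i(x)|\le C\sum_{|j|\le|i|}Df^j(x)^2\le C\ell_\nu/m_\nu(x)^2 .
\end{equation}
At an extremum of $D\log Df^i$ we have $Sf^i=-\frac12(D\log Df^i)^2$.
Therefore $|D\log Df^i|\le C\ell_\nu^{1/2}/\min m_\nu$ everywhere. By (a),
any $x$ is $f^j(y')$ modulo $1$ with $|j|\le2q_{\nu+1}$ and
$m_\nu(y')\asymp\min m_\nu$. The identity
$$
D\log Df^i(x)\,Df^j(y')=D\log Df^{i+j}(y')-D\log Df^j(y')
$$
now gives
\begin{equation}\label{eq:nonlin}
|D\log Df^i(x)|\le C\ell_\nu^{1/2}/m_\nu(x),\qquad |i|\le2q_{\nu+1}.
\end{equation}
Inserting this in (\ref{eq:denjoy}) completes (c).

For (d), let $P_i$ be the Taylor polynomial of $f$ of degree $\max(r,3)$ at
$f^i(x)$. By (P1), on the complex disc of radius $cr^{1-s}$ about this point
we have $|DP_i|\asymp1$ and $|SP_i|\le C$. Put
$$
\Phi_i=P_{i-1}\circ\dots\circ P_0,\qquad
R=c_0\,m_\nu(x)/(\ell_\nu^{1/2}+\ell_\nu r^{s-1}),
$$
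with $c_0$ small. We claim that $0<|D\Phi_i|\le2Df^i(x)$ on the disc of radius
$R$ about $x$, for $0\le i\le q_{\nu+1}$. Suppose this holds for all smaller
indices. By (b) the corresponding images of the disc lie in the discs where
the $P_j$ are controlled. So $D\Phi_i\ne0$, and $|S\Phi_i|R^2\le Cc_0^2$ as
in (\ref{eq:schw}). The function $u=(D\Phi_i/Df^i(x))^{-1/2}$ satisfies
$u''=-\frac12(S\Phi_i)u$ and $u(x)=1$, while $|u'(x)|R\le Cc_0$ by
(\ref{eq:nonlin}). Hence $|u-1|\le1/4$ on the disc, which proves the claim.
Since $\Phi_i$ and $f^i$ have the same $r$-jet at $x$, Cauchy's estimate
gives (d).
\end{proof}

For fixed $r$ this proof uses only finitely many derivatives of $f$, and it
gives
\begin{equation}\label{eq:fixedr}
|D^rG_{\nu+1}|\le C_r\big(\ell_\nu^{1/2}/m_\nu\big)^{r-1}.
\end{equation}
We will combine these bounds with a consequence of Rolle's theorem: if $g$
has $r$ distinct zeros in an interval $Y$, then
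\begin{equation}\label{eq:rolle}
\sup_Y|g|\le|Y|^r\sup_Y|D^rg|/r!.
\end{equation}

For $0\le\nu<M$ put $I_\nu=[x_\nu,G_{\nu-1}x_\nu]$. Fix a periodic
trajectory. It cuts the circle into $q$ \emph{gaps} of the form
$[y,G_{M-1}y]$. Let $I_M$ be a gap containing $x_{M-1}$. We call a level
$0\le\nu<M$ \emph{pinched} if $\min_{I_\nu}m_\nu<\ell_\nu/2$.

\begin{lemma}\label{lm:levels}
(a) Let $0\le\nu\le M$. Then $m_{\nu-1}\asymp\ell_{\nu-1}$ on $G_\nu(I_\nu)$
and on the $c\ell_{\nu-1}^{1/2}$-neighbourhood of $I_\nu$. For $0<i<q_\nu$
the image of the interior of $I_\nu$ under $f^i$ does not meet $I_\nu$ on the
circle.

(b) Let $\ell\ge n^{-s}$, with $n$ large. Then $M\le C\log n$, there are at
most $C\log\log n$ pinched levels, and $\ell_{\nu-1}\ge n^{-\eps/2}$ for every
pinched level $\nu$.
\end{lemma}

\begin{proof}
(a) For $\nu<M$ write $x_\nu=f^i(y')$ modulo $1$, with $|i|\le2q_\nu$ and
$y'\in[x_{\nu-1},G_{\nu-1}x_{\nu-1}]$. By Lemma~\ref{lm:yoccoz}(b),
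$$
m_{\nu-1}(x_\nu)/\ell_{\nu-1}\asymp m_\nu(x_\nu)/m_\nu(y')\ge1 .
$$
So $m_{\nu-1}\asymp\ell_{\nu-1}$ at one point of $I_\nu$. For $\nu=M$ this
holds by definition. The first claim now follows from
Lemma~\ref{lm:yoccoz}(c).

The second claim is clear for $\nu=M$. Let $\nu<M$ and $g=f^i-j$ with
$0<i<q_\nu$. Then $|\rho(g)|\ge\beta_{\nu-1}$. Equality forces
$g=G_{\nu-1}^{\pm1}$, because $i+q_{\nu-1}<q$. In both cases $g$ moves the
interior of $I_\nu$ off $I_\nu$.

(b) The bound on $M$ follows from Lemma~\ref{lm:yoccoz}(c). The other two
claims follow once we show that at a pinched level
$$
\ell_\nu\le C_r\ell_{\nu-1}^{(r+1)/2}\quad\mbox{for every }r\ge2 .
$$
Indeed, then $\ell_\nu\le\ell_{\nu-1}^2$ at all pinched levels $\nu\ge C$, and
$\ell_{\nu-1}\ge c_rn^{-2s/(r+1)}$.

We may assume that $\ell_{\nu-1}$ is so small that
$0.9\le DG_{\nu-1}^j\le1.1$ for $0\le j\le r$. The ratio
$m_\nu\circ G_{\nu-1}^j/m_\nu$ obeys the same bounds. So $m_\nu-0.7\ell_\nu$
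vanishes inside each of the intervals $G_{\nu-1}^j(I_\nu)$, $0\le j<r$. By
(\ref{eq:fixedr}) and (\ref{eq:rolle}),
$0.3\ell_\nu\le C_r\ell_{\nu-1}^r\ell_{\nu-1}^{-(r-1)/2}$.
\end{proof}

\begin{lemma}\label{lm:many}
Let $N(f)\ge N$, with $N$ large. There are an integer $n\ge cN^{1/s}$ and an
interval $B\subset I_M$ such that
$$
\ell\ge n^{-s},\qquad |B|\ge cN^{1/s}n^{-s},\qquad
|G_M-\id|\le e^{-n}\ \mbox{ on }B .
$$
\end{lemma}

\begin{proof}
Put $n=\lfloor(c_1N/\ell)^{1/s}\rfloor$, with $c_1$ small. For large $N$ we
have $\ell\ge\frac12c_1Nn^{-s}\ge n^{-s}$ if $n$ is large, which it is since
$\ell\le1$. Hence $\ell^{-1/2}\le n^{s-1}$. By Lemmas~\ref{lm:yoccoz}(d) and
\ref{lm:levels}(a), $|D^nG_M|\le n!R^{1-n}$ on the $R$-neighbourhood of $I_M$,
where $R=c_2n^{1-s}$ and $c_2$ does not depend on $c_1$.

Every interval $[x,G_{M-1}x)$ has length at most $\ell$ and contains at least
$N$ zeros of $G_M-\id$. Therefore some interval $Y$ of length $R/10$ with
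midpoint in $I_M$ contains at least $NR/(20\ell)$ zeros. (If $R/10\ge\ell$,
any such interval will do. Otherwise cover $I_M$ by
$\lceil10\ell/R\rceil$ of them.) This number is at least $n$ if
$c_1\le c_2/20$. By (\ref{eq:rolle}), $|G_M-\id|\le10^{-n}$ on $Y$. Take
$B=Y\cap I_M$. Its length is at least
$\min(R/20,|I_M|)\ge c\min(n,N)n^{-s}$.
\end{proof}

\section{Opening a bottleneck}
\label{sec:bottleneck}

From now on $n$ is large, and $f=f_{t,\xi}$ is a map as in the previous
section, with all $\xi_\psi\in[0,1]$ and $\ell\ge n^{-s}$.

A \emph{bottleneck of level} $\nu$, $0\le\nu<M$, is a component $J$ of the set
$\{x\in I_\nu:m_\nu(x)<\gamma\}$ whose \emph{width} $\min_Jm_\nu$ is at most
$\gamma/2$. There are finitely many of them, and they occur only at pinched
levels. At both ends of $I_\nu$ we have $m_\nu\asymp\ell_\nu\gg\gamma$, so the
closure of $J$ lies in the interior of $I_\nu$.

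We first construct approximate fractional iterates in a bottleneck. For a map
$G$ and $0\le\vartheta\le1$ put
$$
\Delta^j(x)=\sum_{i=0}^j(-1)^{j-i}\binom jiG^i(x),\qquad
G^{[\vartheta]}(x)=\sum_{j=0}^n\binom\vartheta j\Delta^j(x).
$$
Thus $G^{[0]}=\id$ and $G^{[1]}=G$. The use of Newton interpolation to obtain
exponentially small errors, as in Neishtadt's theorem \cite{Ne}, is due to
Gelfreich and Vieiro \cite{GV}. We need an error which can be summed along an
arbitrarily long trajectory.

\begin{lemma}\label{lm:interp}
Let $H=n^\eps$. Suppose that on the $H^{-1}$-neighbourhood of an interval $J$
we have $G=\id+m$, $m>0$ and $|D^rG|\le H^{r-1}r!^s$ for $r\ge2$. Suppose also
that $m\le2\gamma$ on $J$. Then for $x\in J$ and $0\le\vartheta\le1$,
\begin{gather}
|Dm(x)|\le C\sqrt{Hm(x)},\label{eq:glaeser}\\
|G^{[\vartheta]}x-x|\le Cn\,m(x),\qquad
|G(G^{[\vartheta]}x)-G^{[\vartheta]}(Gx)|\le e^{-20n}m(x)^2 .\label{eq:comm}
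\end{gather}
\end{lemma}

\begin{proof}
Write $m_0=m(x)$. Positivity of $m$ at $x\pm\sqrt{m_0/H}$ gives
(\ref{eq:glaeser}). Fix $\eps'>0$ with $(s+3\eps)(1-2\eps')>s+\eps$, and put
$\Lambda=m_0^{-\eps'}$ and $R=\Lambda nm_0$. Then $H\Lambda^2n^sm_0\le1$, so
$$
HR^2\le n^{2-s}m_0,\qquad Hn^{s-1}R\le1/\Lambda .
$$
Let $P$ be the Taylor polynomial of $m$ of degree $n$ at $x$. On the complex
disc of radius $R$ about $x$ we get
$|P-m_0|\le C\sqrt{Hm_0}\,R+CHR^2\le m_0$. On the real diameter of this disc
$|P-m|\le(C/\Lambda)^n$.

Consider $G_\zeta=\id+\zeta P$ and the corresponding differences
$\Delta_\zeta^j$. The operator $g\mapsto g\circ G_\zeta-g$ raises the order of
vanishing at $\zeta=0$, so $\Delta^j_\zeta=O(\zeta^j)$. For
$|\zeta|\le\Lambda/8$ the first $n+1$ iterates of $x$ stay within $R/2$ of
$x$. By the Schwarz lemma,
$$
|\Delta_\zeta^j(x)|,\ |\Delta_\zeta^j(G_\zeta x)|\le
R\,(16|\zeta|/\Lambda)^j,\qquad 1\le j\le n .
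$$
As $|\binom\vartheta j|\le1$, we get $|G_1^{[\vartheta]}x-x|\le Cnm_0$, and
the function
$$
E(\zeta)=G_\zeta(G_\zeta^{[\vartheta]}x)-G_\zeta^{[\vartheta]}(G_\zeta x)
$$
is holomorphic and bounded by $1$ for $|\zeta|\le\Lambda/64$.

The Taylor coefficients of $E$ are polynomials in $\vartheta$. If $\vartheta$
is a natural number, then
$G_\zeta^{[\vartheta]}=G_\zeta^\vartheta+O(\zeta^{n+1})$, so the coefficients
of order at most $n$ vanish. Hence they vanish for every $\vartheta$, and
$|E(1)|\le(64/\Lambda)^{n+1}$.

Finally, $G$ is $2$-Lipschitz on the real diameter. Replacing $G_1$ by $G$
therefore changes all the expressions above by at most $(C/\Lambda)^n$, with
a larger $C$. For large $n$ we have
$(C/\Lambda)^n=(Cm_0^{\eps'})^n\le\frac12e^{-20n}m_0^2$.
\end{proof}

The next lemma is the surgery. It reduces the time of passage through a
bottleneck, however long, to $\tilde T=\lceil\lambda^{-5/4}\rceil$.

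\begin{lemma}\label{lm:surgery}
Let $J$ be a bottleneck of level $\nu$ and width at most $\lambda^3$, and let
$G=G_\nu$. There are a plateau $\psi_J$ of generation $n$, a number
$w_J\in[-1,1]$, a point $x_J$ and an integer $T$ with
$[x_J,G^{T+1}x_J]\subset J$, for which the following holds. Let $\tilde f$ be
obtained from $f$ by adding $w_J$ to $\xi_{\psi_J}$, and put
$\tilde G=G\circ f^{-1}\circ\tilde f$.
\begin{itemize}
\item[(a)] For all values of the parameters and coefficients,
$\partial f/\partial\xi_{\psi_J}$ is supported in $[G^3x_J,G^{T-3}x_J]$ and is
at least $c\lambda$ on $J\cap\{m_\nu\le\gamma/2\}$.
\item[(b)] $\tilde G^{\tilde T}x_J=G^Tx_J$. On $[x_J,Gx_J]$ we have
$$
|\tilde G^{\tilde T}-G^T|\le e^{-9n},\qquad
|\log D\tilde G^{\tilde T}-\log DG^T|\le e^{-9n},
$$
and $\lambda^4\le D\tilde G^i\le\lambda^{-4}$ for $0\le i\le\tilde T$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume $G>\id$; the other case is symmetric, with $w_J<0$. Write $m=m_\nu$. By
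Lemmas~\ref{lm:yoccoz}(d) and \ref{lm:levels},
$|D^rG|\le(Cn^{\eps/2})^{r-1}r!^s$ for $r\ge2$ on the
$n^{-\eps}$-neighbourhood of $J$. So Lemma~\ref{lm:interp} applies to $G$.

Let $A$ be the convex hull of $J\cap\{m\le\gamma/2\}$. By (\ref{eq:glaeser}),
its distance from the ends of $J$ is at least $c\sqrt{\gamma/H}\gg\sigma$. Let
$\psi_J$ be the plateau given by (P3) for $A$. Take $x_J\in J$ at distance
$\sigma$ from the left end of $J$, and let $T$ be the first time at which
$G^Tx_J$ is within $2\sigma$ of the right end. Then (a) holds.

\emph{Choice of $w_J$.} For $w\in[\lambda^2,1]$ let $\tilde G_w=\id+\tilde m$
be the map obtained by adding $w$ to the coefficient. Gevrey bounds are
preserved, up to constants, by inversion and composition. So
$f^{-1}\circ\tilde f$ satisfies (P1), and Lemma~\ref{lm:interp} applies to
$\tilde G_w$ too. On $J$ we have $m\le\tilde m\le m+Cw\lambda$ and
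$\tilde m\ge cw\lambda$.

For $w=1$ the trajectory of $x_J$ leaves $J$ in at most $C/\lambda\ll\tilde T$
steps. For $w=\lambda^2$ we have $\min_J\tilde m\le C\lambda^3$. By
(\ref{eq:glaeser}), $\tilde m\le CH\lambda^3$ on an interval of length
$\lambda^{3/2}$ around the minimum, and crossing it takes at least
$c\lambda^{-3/2}/H\gg\tilde T$ steps. By continuity there is
$w_J\in[\lambda^2,1]$ such that $\tilde G=\tilde G_{w_J}$ satisfies
$\tilde G^{\tilde T}x_J=G^Tx_J$.

\emph{Comparison of the passages.} The ratio $m(Gy)/m(y)$ is a value of $DG$
on $[y,Gy]$. So for a piece of trajectory $y,\dots,G^iy$ in $J$,
\begin{equation}\label{eq:dist}
DG^i(y)=e^{O(H)}\,m(G^iy)/m(y).
\end{equation}
The same holds for $\tilde G$, which gives the last claim of (b).

Put $y_i=G^ix_J$ and $y'_i=G^{[\vartheta]}y_i$. By (\ref{eq:comm}) the
interval $[Gy'_i,y'_{i+1}]$ has length at most $e^{-20n}m(y_i)^2$ and lies
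within $Cn\,m(y_i)$ of $y_i$. Within this distance $m\asymp m(y_i)$, by
(\ref{eq:glaeser}). So the interval is at most $Cn$ steps away from $y_i$.
Since $n\gamma\ll\sigma$, its first $T-i-1$ images stay in $J$. Summing the
lengths of the last images with the help of (\ref{eq:dist}), we obtain
$$
|G^T(G^{[\vartheta]}x_J)-G^{[\vartheta]}(G^Tx_J)|
\le e^{CH}e^{-20n}\sum_{i<T}m(y_i)\le e^{-19n}.
$$
The same estimate holds for $\tilde G$ and $\tilde T$. At the points $x_J$ and
$G^Tx_J$ we have $G^{[\vartheta]}=\tilde G^{[\vartheta]}$, since the next $n$
iterates of these points lie where $G=\tilde G$. As $\vartheta$ varies,
$G^{[\vartheta]}x_J$ covers $[x_J,Gx_J]$. Hence
$|\tilde G^{\tilde T}-G^T|\le2e^{-19n}$ on this interval, whose length is at
least $\gamma/2$. By (\ref{eq:dist}), both maps have first derivative
$e^{O(H)}$ and second derivative at most $e^{CH}/\gamma$ there. Interpolating
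between the $C^0$ and $C^2$ bounds finishes the proof.
\end{proof}

\section{Shortening of trajectories}
\label{sec:short}

We now decide which bottlenecks to open. Put $d=\lfloor\sqrt{\log n}\rfloor$.
By Lemma~\ref{lm:levels} there are at most $d$ pinched levels. At each of them
record the $k+1$ smallest widths of bottlenecks, or all the widths if there
are fewer. Let $L_j=\lambda^{-d^{4j}}$. One of the intervals
$[1/L_{j+1},1/L_j)$, $1\le j\le(k+1)d+1$, contains no recorded width. For this
$j$ put
$$
L=L_j,\qquad K=L^{2d^2},\qquad \delta=1/L_{j+1}=L^{-d^4}.
$$
Since $d^{Cd}=n^{o(1)}$, for every constant $C$ we have
\begin{equation}\label{eq:scales}
n^C\ll\lambda^{-1},\qquad\lambda^{-C}\ll L,\qquad
K^C\ll\delta^{-1}\ll e^{n/10}.
\end{equation}

Call a bottleneck \emph{narrow} if its width is less than $1/L$. Let $\bar\nu$
be the first level with more than $k$ narrow bottlenecks, and let
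$\bar\nu=M$ if there is no such level. Let $\Cc$ be the set of narrow
bottlenecks of levels less than $\bar\nu$; then $|\Cc|\le kd$. If $\bar\nu<M$,
let $\Tc$ consist of the $k+1$ narrowest bottlenecks of level $\bar\nu$.
Otherwise let $\Tc$ be empty. By the choice of $L$, \emph{all bottlenecks in
$\Cc\cup\Tc$ have width less than $\delta$}. In particular
Lemma~\ref{lm:surgery} applies to them.

Let $J$ be a bottleneck of level $\nu$ and $0\le i<q_\nu$. By
Lemmas~\ref{lm:yoccoz}(b) and \ref{lm:levels}(a), $Df^i\le C$ on $I_\nu$, so
$m_\nu\le C\gamma\ll\ell$ on $f^i(J)$. Since also $\sigma\ll\ell^{1/2}$,
Lemmas~\ref{lm:yoccoz}(c) and \ref{lm:levels}(a) give the following separation
property.
\begin{itemize}
\item[(S)] For $0\le i<q_\nu$ the arc $f^i(J)$ misses $I_{\nu'}$ and
$G_{\nu'}(I_{\nu'})$ for all $\nu'>\nu$, and it misses the
$C\sigma$-neighbourhood of $I_M$. If $i>0$, it also misses $I_\nu$.
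\end{itemize}
In particular, distinct bottlenecks are disjoint.

For $J\in\Cc$ of level $\nu$, put $J'=[x_J,G_\nu^Tx_J)$ and call
$\bigcup_{0\le i<q_\nu}f^i(J')$ the \emph{tube} of $J$. Let $Z_\nu\subset\T$
be the union of the tubes of all $J\in\Cc$ of levels less than $\nu$. Let
$f_{(\nu)}$ be obtained from $f$ by replacing $\xi_{\psi_J}$ with
$$
u_J=\xi_{\psi_J}+w_J
$$
for all these $J$. Near every point outside $Z_\nu$ it coincides with $f$.

\begin{proposition}\label{pr:short}
Let $0\le\nu\le\bar\nu$ and $x\in I_\nu$. There is a sequence
$y_0=x,y_1,\dots,y_Q=f^{q_\nu}(x)$ in $\T$ with the following properties,
where $\Pi_j=\prod_{i<j}Df_{(\nu)}(y_i)$.
\begin{itemize}
\item[(a)] $Q\le K$, $\ K^{-1}\le\Pi_j\le K$ and
$|y_{j+1}-f_{(\nu)}(y_j)|\le e^{-8n}$.
\item[(b)] The terms lying outside $Z_\nu$ are exactly the points of the
trajectory $x,\dots,f^{q_\nu}(x)$ lying outside $Z_\nu$, in the same order. If
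such a term $y_j$ corresponds to $f^i(x)$, then
$|\log\Pi_j-\log Df^i(x)|\le e^{-8n}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $l\le d$ be the number of pinched levels less than $\nu$. We use induction
on $\nu$ and prove sharper bounds: $K$ is replaced by $K_l=L^{(d+4)(l+1)}$,
and $e^{-8n}$ is replaced by $le^{-9n}$ in (a) and by $lje^{-9n}$ in (b).

\emph{Points outside the tubes.} Let $y\notin Z_\nu$ and $0\le\nu'<\nu$. Write
$y=f^i(y')$ with $y'\in I_{\nu'}$ and $|i|\le2q_{\nu'}$. By
Lemma~\ref{lm:yoccoz}(b),
$$
m_{\nu'}(y)/m_{\nu'-1}(y)\asymp m_{\nu'}(y')/\ell_{\nu'-1}.
$$
If $\nu'$ is not pinched, then $m_{\nu'}(y')\ge\ell_{\nu'}/2$. If it is
pinched, then $m_{\nu'}(y')\ge1/L\ge\ell_{\nu'}/L$. For otherwise $y'$ would
lie in some $J\in\Cc$, at least three steps from the ends of $J'$ by
Lemma~\ref{lm:surgery}(a), and $y$ would lie in the tube of $J$. Multiplying
over $\nu'$ and using $M\le C\log n$, we get
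$$
m_{\nu-1}(y)\ge c^\nu L^{-d}\ell\ge L^{-d-1}.
$$
By Lemma~\ref{lm:yoccoz}(a,b), at most $CL^{d+1}$ of the points $f^i(x)$,
$0\le i\le q_\nu$, lie outside $Z_\nu$, and for them
$cL^{-d-1}\le Df^i(x)\le C$. If $Z_\nu$ is empty, the trajectory itself is the
required sequence.

\emph{Passages.} Let $J\in\Cc$ have level $\nu'<\nu$, and write
$G=G_{\nu'}$. A trajectory can enter the tube of $J$ only at a point
$y\in[x_J,Gx_J)$. It then stays in the tube for $Tq_{\nu'}$ steps and arrives
at $G^Ty\in J\setminus J'$. We call this stay a \emph{passage}.

By (S), the points $x$ and $f^{q_\nu}(x)$ lie outside $Z_\nu$, so our
trajectory contains only complete passages. Again by (S), tubes of the same
level are disjoint, and a passage of level less than $\nu'$ contains neither
$y$ nor $G^Ty$. Hence two passages are nested or disjoint. No passage begins
in $J\setminus J'$. It follows that each maximal passage is preceded and
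followed by a point outside $Z_\nu$. So there are at most $CL^{d+1}$ maximal
passages.

\emph{Replacement.} Consider a maximal passage, with $J,\nu',G,y$ as above.
Let $\tilde G=G\circ g$, $g=f^{-1}\circ\tilde f$, be the map of
Lemma~\ref{lm:surgery}. For $0\le i<\tilde T$ the points $\tilde G^iy$ and
$g(\tilde G^iy)$ lie in $J'$. The induction hypothesis for level $\nu'$
provides a sequence from $g(\tilde G^iy)$ to $\tilde G^{i+1}y$. Replace its
first term by $\tilde G^iy$. Near this point
$f_{(\nu)}=f_{(\nu')}\circ g$. The intermediate terms lie in $Z_{\nu'}$ or in
the arcs $f^j(J')$, $0<j<q_{\nu'}$. So they lie in $Z_\nu$, and by (S) we have
$f_{(\nu)}=f_{(\nu')}$ near them.

Concatenate these $\tilde T$ sequences, replace the last point
$\tilde G^{\tilde T}y$ by $G^Ty$, and substitute the result for the passage.
By Lemma~\ref{lm:surgery}(b), this adds at most $e^{-9n}$ to one jump and at
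most $e^{-9n}$ to the error in the logarithm of the derivative.

After all maximal passages have been replaced, (b) and the bound on the jumps
hold. The length is at most $CL^{d+1}\tilde TK_{l-1}\le K_l$. Every $\Pi_j$
and $\Pi_j^{-1}$ is at most $CL^{d+1}\lambda^{-4}K_{l-1}\le K_l$.
\end{proof}

\section{Case of Gevrey families}
\label{sec:count}

Short trajectories depend on the parameters in a controlled way. In the next
lemma $F_p=f_{t,\xi}$, where the vector $p$ consists of $t$ and at most $n$ of
the coefficients $\xi_\psi$, $z_\psi$ listed in (P2). The other coefficients
are frozen. Distances are measured in the maximum norm. We call a trajectory
$x,\dots,F_p^Q(x)$ \emph{tame} if $Q\le K$ and $(2K)^{-1}\le DF_p^j(x)\le2K$
for $j\le Q$.

\begin{lemma}\label{lm:tame}
Let $\eta\le K^{-20}$ and $Q\le K$. Suppose that
$|y_{j+1}-F_{p_0}(y_j)|\le\eta$ for $j<Q$, and that the products
$\Pi_j=\prod_{i<j}DF_{p_0}(y_i)$ lie in $[(2K)^{-1},2K]$. If
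$|p-p_0|\le\eta$ and $|x-y_0|\le\eta$, then for $j\le Q$
$$
|F_p^j(x)-y_j|\le K^4\eta,\qquad|\log DF_p^j(x)-\log\Pi_j|\le K^8\eta .
$$
Moreover, the partial derivatives of $F_p^Q(x)$ in $(p,x)$ of order
$1\le r\le n$ are bounded by $K^{21r}$.
\end{lemma}

\begin{proof}
By (P2) the deviations $e_j=F_p^j(x)-y_j$ satisfy
$$
|e_{j+1}-DF_{p_0}(y_j)e_j|\le n^C(\eta+|e_j|^2).
$$
Since $\Pi_j/\Pi_i\le4K^2$, induction gives $|e_j|\le K^4\eta$. The second
bound follows, as $DF_{p_0}(y_j)\ge(2K)^{-2}$.

Now replace $F$, at each point of the trajectory of $(p,x)$, by its Taylor
polynomial of degree $n$ in all the variables. This does not change the
$n$-jet of the composition. The same induction applies to complex deviations.
It shows that the composition of the polynomials varies by less than $1$ on
the polydisc of radius $K^{-20}$. It remains to apply Cauchy's estimate.
\end{proof}

\begin{theorem-proof}{thr:main}
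We prove Proposition~\ref{pr:main}. Let $W_1$ be a large constant, fixed
below. Let $\mathcal E_n$ be the event that for some $t$ the map
$f=f_{t,\xi}$ has $Df\ge a$, a rational rotation number and $\ell\ge n^{-s}$,
and $|G_M-\id|\le e^{-n}$ on an interval $B\subset I_M$ of length at least
$W_1\tau$. By Lemma~\ref{lm:many}, for large $N$ the event in the proposition
is contained in the union of the $\mathcal E_n$ with $n\ge cN^{1/s}$. So it
suffices to show that $\mathcal E_n$ has outer probability at most
$\lambda=\exp(-n^{1-\eps})$ for large $n$.

\medskip
\emph{Step 1: a system of approximate equations.} Suppose that $\mathcal E_n$
occurs, and apply Section~\ref{sec:short} to $f$. The unknowns will be
$$
v=(t,(u_J)_{J\in\Cc})\in\R^b,\qquad b=k+|\Cc| .
$$
We \emph{select} $b+1$ functions of generation $n$: the plateaus $\psi_J$ for
$J\in\Cc\cup\Tc$ and, if $\bar\nu=M$, also $k+1$ peaks described below. These
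peaks affect $f$ only in the $C\sigma$-neighbourhood of $I_M$.

Let $J\in\Cc\cup\Tc$ have level $\nu$. Define $F=F_{J,v,\zeta}$ as follows.
The coefficient of $\psi_J$ is $\zeta$. The coefficient of $\psi_{J_1}$ is
$u_{J_1}$ for each $J_1\in\Cc$ of level less than $\nu$. All other selected
coefficients are zero, and the unselected ones are unchanged.

Let $x$ be a point of minimum of $m_\nu$ in $J$. Then $|G_\nu x-x|<\delta$ and
$DG_\nu(x)=1$. Take the sequence of Proposition~\ref{pr:short} which starts at
$x$. By (S), for $\zeta=\xi_{\psi_J}$ we have $F=f_{(\nu)}$ near
$y_0,\dots,y_{Q-1}$. Apply Lemma~\ref{lm:tame} with $\eta=e^{-8n}$. We find
that for $\zeta=\xi_{\psi_J}$ the trajectory $x,\dots,F^Q(x)$ is tame and
\begin{equation}\label{eq:A}
|F^Q(x)-x|\le2\delta,\qquad|DF^Q(x)-1|\le\delta,\qquad
\partial_\zeta F^Q(x)\ge K^{-1}.
\end{equation}
The first distance is measured on the circle. For the last inequality, note
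that all terms in the chain rule for $\partial_\zeta F^Q$ are nonnegative, and
that the first one is at least $c\lambda$.

Now let $\bar\nu=M$. Choose points $x^0,\dots,x^k\in B$ from the grid
$\tau\Z\cap[0,1)$, at distance at least $cW_1\tau$ from each other and from
the ends of $I_M$. Select the peaks given by (P4) for these points, with
variables $z=(z_0,\dots,z_k)$. Consider the matrix
$$
A_{ii'}=\frac{\partial f^q(x^i)}{\partial z_{i'}}
=\sum_{j=0}^{q-1}\frac{Df^q(x^i)}{Df^{j+1}(x^i)}\,
\frac{\partial f}{\partial z_{i'}}(f^jx^i).
$$
Only points $f^jx^i$ within $C\sigma$ of $I_M$ contribute. For them the
weights are $\asymp1$, and the gaps in this region have length
$\asymp\ell\ge W_1\tau$. The points $f^jx^i$, $0\le j<q$, lie in different
gaps. So (P4) gives
$$
A_{ii}\ge c,\qquad 0\le A_{ii'}\le C\sum_{j\ge1}(jW_1)^{-2}
\quad\mbox{for }i\ne i'.
$$
We fix $W_1$ so large that $\|A^{-1}\|\le C$. In particular the selected peaks
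are distinct.

Let $F=F_{v,z}$ have the coefficients $u_J$ for $J\in\Cc$ and the peak
variables $z$. At the true value of $z$ this is $f_{(M)}$. Apply
Proposition~\ref{pr:short} and Lemma~\ref{lm:tame} to each $x^i$. The terms in
$Z_M$ do not contribute to the derivatives in $z$, and the remaining terms
reproduce the sum for $A_{ii'}$ up to an error $K^Ce^{-8n}$. So at the true
value of $z$ there are tame trajectories $x^i,\dots,F^{Q_i}(x^i)$ with
\begin{equation}\label{eq:B}
|F^{Q_i}(x^i)-x^i|\le2e^{-n}\quad(0\le i\le k),\qquad
\Big\|\Big(\frac{\partial F^{Q_i}(x^i)}{\partial z_{i'}}\Big)^{-1}\Big\|\le C .
\end{equation}

\medskip
\emph{Step 2: reduction to polynomials.} Fix $L$ and $b\le k(d+1)$; there are
at most $Cd^2$ choices. Fix also the following data:
\begin{itemize}
\item the selected functions, with their roles and levels;
\item the integers $Q$, $Q_i$ and the grid points $x^i$;
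\item a closed box of side $K^{-50}/10$ for the vector formed by $v$ and all
the pairs $(\zeta,x)$ in (\ref{eq:A}).
\end{itemize}
There are at most $K^{C(b+1)}$ choices. Finally, fix all unselected
coefficients. The maps $F$ are now given functions of their displayed
variables, while the $b+1$ selected coefficients are still independent and
uniform in $[0,1]$. We forget how the system was obtained and bound the
probability that it has a solution in the box. Here the system consists of
(\ref{eq:A}) for every selected plateau, (\ref{eq:B}) if peaks are selected,
and tameness. Solvability is a closed condition, so Fubini's theorem applies.

We may assume that there is a solution for some values of the selected
coefficients. At this solution, subtract the nearest integer from each
function $F^Q(x)-x$ or $F^{Q_i}(x^i)-x^i$, and take the Taylor polynomial $E$
of degree $n-1$. By Lemma~\ref{lm:tame}, within distance $K^{-50}$ of the
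solution the $C^1$-error is less than $e^{-2n}$, the first and second
derivatives of $E$ are at most $K^{43}$, and the first derivatives vary by at
most $K^{-6}$. The whole range of $z$ lies well within this distance.

\medskip
\emph{Step 3: the plateau equations.} We claim that if $v$ is confined to a
cube of side $3\delta$, then each condition (\ref{eq:A}) confines
$\xi_{\psi_J}$ to a set of measure at most $K^C\delta$.

Freeze $v$ at the centre of the cube. A solution gives a point $(\zeta,x)$
where $|E|$ and $|\partial_xE|$ are at most $K^C\delta$. On the whole square
of radius $K^{-50}$ we have $\partial_\zeta E\ge(2K)^{-1}$. So, moving $\zeta$
by at most $K^C\delta$, we reach the part of the curve $E=0$ in this square on
which $|\partial_xE|\le K^C\delta$.

By Milnor's theorem \cite{Mi}, a real algebraic set in $\R^r$ defined by
polynomials of degree at most $n$ has at most $(2n)^r$ components. Writing
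each inequality $g\ge0$ as $g=w^2$, we see that our part of the curve has at
most $n^C$ components. Each of them is a graph over an interval of the
$x$-axis, possibly a point, with slope at most $K^C\delta$. The claim follows.

If no peaks are selected, there are $b+1$ conditions (\ref{eq:A}). Covering
the range of $v$ by $\delta^{-b}$ cubes, we bound the probability by
$\delta^{-b}(K^C\delta)^{b+1}$.

\medskip
\emph{Step 4: the peak equations.} Suppose that peaks are selected. Let
$\zeta=e^{n/2}z\in\R^{k+1}$ now denote the vector of their coefficients, and
let $E_i$ be the polynomials coming from (\ref{eq:B}). Put
$$
\hat E_i(v,\zeta)=e^{n/2}E_i(v,e^{-n/2}\zeta).
$$
Let $\Omega$ be the open region in which $v$ is within $K^{-50}$ of the fixed
solution and $|\zeta|<3$. In $\Omega$ the matrix
$\partial\hat E/\partial\zeta$ is within $CK^{-6}$ of a constant matrix with
bounded inverse. So the algebraic set $V=\{\hat E=0\}$ is, inside $\Omega$, a
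manifold of dimension $b$. A solution of (\ref{eq:B}) has
$|\hat E|\le3e^{-n/2}$, so it lies within $Ce^{-n/2}\le\delta$ of $V$.

We count the cubes meeting $V$ by the standard argument of Vitushkin and
Yomdin \cite{YC}, keeping track of the dimension $r=b+k+1$. Translate the
$\delta$-grid so that $V\cap\Omega$ misses all its planes of dimension at most
$k$. If a closed cube of the grid lies in $\Omega$ and meets $V$, take a face
of least dimension which meets $V$. This dimension is at least $k+1$, and the
relative interior of the face contains a component of the intersection of $V$
with the plane of the face. At most $C^r\delta^{-b}$ such planes meet
$\Omega$. Each carries at most $(2n)^r$ components, and each face belongs to
at most $2^r$ cubes. So the solutions $(v,\zeta)$ of (\ref{eq:B}) are covered
by $(Cn)^r\delta^{-b}$ cubes of side $3\delta$.

Each of these cubes confines the $k+1$ peak coefficients to a set of measure
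$(3\delta)^{k+1}$. By Step 3 it confines each of the $b-k$ plateau
coefficients to a set of measure $K^C\delta$. Thus in this case too the
probability is at most $K^{C(b+1)}\delta$.

\medskip
Summing over the data of Step 2, for given $L$ and $b$ we get
$$
K^{C(b+1)}\delta\le L^{Cd^3-d^4}\le\lambda^2 .
$$
Hence $\mathcal E_n$ has outer probability at most $Cd^2\lambda^2\le\lambda$.
This proves Proposition~\ref{pr:main} and the theorem.
\end{theorem-proof}

\section{Case of smooth families}

\begin{theorem-proof}{thr:smooth}
Any compactly supported probability measure gives positive mass to a compact
set of arbitrarily small diameter. Translate such a set to a set $\mathcal K$
close to the function $\phi(t,x)=t_1$. It suffices to find
$\omega\in C^\infty(\T)$ such that all families in $\mathcal K+\omega$ consist
of diffeomorphisms and have infinite cyclicity. Let $U$ be an open
neighbourhood of zero in $C^\infty(\T)$ such that each family in
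$\mathcal K+U$ consists of diffeomorphisms and takes all rotation numbers in
$[1/4,3/4]$.

Say that $f$ has property $\mathcal P_N$ if, for some $p/q$, the function
$f^q-p-\id$ changes sign at least $N$ times on a closed arc $B$ with
$f^i(B)\cap B=\emptyset$ for $0<i<q$. This property is open and implies
$N(f)\ge N$. Let $U_N$ be the set of $\omega\in U$ for which every family in
$\mathcal K+\omega$ contains a map with property $\mathcal P_N$. It is open,
since $\mathcal K$ is compact. By Baire's theorem it remains to show that
$U_N$ is dense in $U$.

Fix $\omega\in U$ and a convergent $p/q$ of $(\sqrt5-1)/2$ with $q$ large. In
each family from $\mathcal K+\omega$ take a map $f$ with $\rho(f)=p/q$.
Lemma~\ref{lm:yoccoz}(a--c) and (\ref{eq:fixedr}) hold uniformly for these
maps. Since $\beta_{\nu-1}<3\beta_\nu$ for $0\le\nu<M$, we have
$m_{M-1}\ge C_1^{-M}$ for some constant $C_1>1$. Put $\delta=(2C_1)^{-M}$.

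The function $G_M-\id$ has a zero in every interval $[x,G_{M-1}x)$. By
(\ref{eq:fixedr}) and (\ref{eq:rolle}) it is at most $C_r\ell^{(r+1)/2}$ in
modulus. As $\ell\le Ce^{-cM}$, we get $G_M-\id=O(\delta^r)$ for every $r$.

Let $B=[0,\delta]$. A map $f^i-j$ with $0<i<q$ either has rotation number
greater than $1/q$ in modulus, or equals $G_{M-1}^{\pm1}G_M^l$ with $|l|\le1$.
In both cases it moves every point by more than $\delta$. So
$f^i(B)\cap B=\emptyset$ for $0<i<q$.

Fix $r\ge2$ and a smooth function $g$ supported in $(0,1)$ which changes sign
$N$ times. Let $\psi(x)=\delta^rg(x/\delta)$, regarded as a function on the
circle. On $B$,
$$
(f+\psi)^q-p-\id=(G_M-\id)+\Theta\psi,\qquad\Theta\asymp1,
$$
because $Df^{q-1}\asymp1$. For large $q$ the map $f+\psi$ therefore has
property $\mathcal P_N$. The function $\psi$ is the same for all the families,
so $\omega+\psi\in U_N$ as soon as $\omega+\psi\in U$. Finally, $\psi\to0$ in
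$C^{r-1}$ as $q\to\infty$, and $r$ is arbitrary.
\end{theorem-proof}

\section{Vector fields on the torus}

\begin{theorem-proof}{thr:torus}
Use coordinates $(x,y)$ on $\T^2$. As plateaus and peaks of generation $n$
take
$$
\lambda\,(\mathbf 1_A*\chi_\sigma)(x)\,\chi_\sigma(y-\sigma),\qquad
e^{-n/2}\tau^{-1}\kappa_n(x-x')\,\kappa_n(y-\sigma),
$$
with $A$ and $x'$ as in Section~\ref{sec:random}. The same estimates of the
norms hold if $W$ is large, and we define $\omega_\xi$ and $\mu$ as before.
Closed trajectories of $V_t+(\omega_\xi,0)$ correspond bijectively to periodic
trajectories of the map $f=f_{t,\xi}$ from $y=0$ to $y=1$ of the equation
$$
\frac{dx}{dy}=\frac{v_1+\omega_\xi}{v_2}.
$$
Clearly $Df\asymp1$. By Proposition~\ref{pr:main} it is enough to check
(P1)--(P4).

The $j$-jet of $f$ at a point does not change if the right-hand side is
replaced by its Taylor polynomial of degree $j$ in $x$ along the corresponding
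solution. This polynomial is $C$-Lipschitz in the complex
$cj^{1-s}$-neighbourhood of the solution. Gronwall's inequality and Cauchy's
estimate give (P1). For (P2) argue in the same way with the Taylor polynomial
of degree $n$ in $x$ and in the other variables involved, on a polydisc of
radius $n^{-C}$.

Let $X(y)$ be the solution with $X(0)=x$. The variational equation gives
$$
\frac{\partial f}{\partial\xi_\psi}(x)=
\int_0^{2\sigma}\Theta(y)\,\psi(X(y),y)\,dy,\qquad\Theta\asymp1,
$$
and $X(y)=x+O(\sigma)$ in this integral. To get (P3), take the plateau whose
arc is obtained by enlarging the given arc by $C\sigma$ on each side and
rounding outwards to the grid.

For (P4), let $X_0$ be the solution starting at $x_0$, and choose $x'$ within
$\tau$ of $X_0(\sigma)$. The statement about the support is clear. The part
$|y-\sigma|\le c\tau$ of the integral shows that
$\partial f/\partial z_\psi(x_0)\ge c$, and
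$0\le\partial f/\partial z_\psi\le C$ everywhere. Now let
$R=|x-x_0|\ge C\tau$. Then $|X(y)-x'|\ge cR$ for $|y-\sigma|\le cR$, and this
range contributes at most $C(\tau/R)^4$ to $\partial f/\partial z_\psi(x)$.
The range $|y-\sigma|\ge cR$ contributes at most $C(\tau/R)^3$. This proves
(P4).
\end{theorem-proof}

\begin{thebibliography}{HSY92}

\bibitem[Chr72]{Ch} J.~P.~R. Christensen. On sets of Haar measure zero in
abelian Polish groups. \emph{Israel J. Math.} 13 (1972), 255--260.

\bibitem[GV24]{GV} V.~Gelfreich and A.~Vieiro. On exponentially accurate
approximation of a near the identity map by an autonomous flow.
arXiv:2411.03188.

\bibitem[Gul26]{Gu} A.~Gulkanov. A solution of the Hilbert--Arnold problem.
arXiv:2612.11525.

\bibitem[HSY92]{HSY} B.~R. Hunt, T.~Sauer and J.~A. Yorke. Prevalence: a
translation-invariant ``almost every'' on infinite-dimensional spaces.
\emph{Bull. Amer. Math. Soc.} 27 (1992), 217--238.

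\bibitem[Ily02]{Il} Yu.~Ilyashenko. Centennial history of Hilbert's 16th
problem. \emph{Bull. Amer. Math. Soc.} 39 (2002), 301--354.

\bibitem[IY95]{IY} Yu.~Ilyashenko and S.~Yakovenko. Finite cyclicity of
elementary polycycles in generic families. \emph{Amer. Math. Soc. Transl.
Ser.~2} 165 (1995), 21--95.

\bibitem[KH07]{KH} V.~Kaloshin and B.~R. Hunt. Stretched exponential estimates
on growth of the number of periodic points for prevalent diffeomorphisms~I.
\emph{Ann. of Math.} 165 (2007), 89--170.

\bibitem[Koz13]{Ko} O.~Kozlovski. Cyclicity in families of circle maps.
arXiv:1303.4245.

\bibitem[Mil64]{Mi} J.~Milnor. On the Betti numbers of real varieties.
\emph{Proc. Amer. Math. Soc.} 15 (1964), 275--280.

\bibitem[Nei84]{Ne} A.~I. Neishtadt. The separation of motions in systems with
rapidly rotating phase. \emph{J. Appl. Math. Mech.} 48 (1984), 133--139.

\bibitem[NPT83]{NPT} S.~Newhouse, J.~Palis and F.~Takens. Bifurcations and
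stability of families of diffeomorphisms. \emph{Publ. Math. IH\'ES} 57 (1983),
5--71.

\bibitem[Ope26]{OA} OpenAI. Uniform bounds for planar polynomial limit cycles.
Preprint, September 2026, github.com/openai/math.

\bibitem[Shi26]{Sh} I.~Shilin. Generic families of circle diffeomorphisms have
many coexisting periodic orbits. arXiv:2604.16125.

\bibitem[Yak85]{Ya} M.~V. Yakobson. The number of periodic trajectories for
analytic diffeomorphisms of a circle. \emph{Funct. Anal. Appl.} 19 (1985).

\bibitem[Yoc84]{Yo} J.-C. Yoccoz. Conjugaison diff\'erentiable des
diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition
diophantienne. \emph{Ann. Sci. \'Ecole Norm. Sup.} 17 (1984), 333--359.

\bibitem[YC04]{YC} Y.~Yomdin and G.~Comte. \emph{Tame Geometry with
Application in Smooth Analysis}. Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
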